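\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\Rn{{\mathbb R}^n}
\def\Rinfty{{\mathbb R}^\infty}
\def\K{\mathbb K}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{There is no small tame CW decomposition\\ of the real Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Anderson and Davis proved that no triangulation of $G(3,\Rinfty)$ refines the matroid stratification. We show that no CW decomposition does, and we measure the obstruction in finite dimensions: for $3\le k\le n-3$, the least number of cells in a CW decomposition of $G(k,\Rn)$ refining the matroid stratification is $2^{2^{\Theta(k(n-k))}}$. The proof composes M\"obius transformations by intersecting hypersurfaces and passing to boundaries. It also produces compact semialgebraic sets that have no triangulation of singly exponential size.
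\end{abstract}

Let $G(k,\Rn)$ be the manifold of $k$-dimensional subspaces of $\Rn$, and let $G(k,\Rinfty)$ be the colimit of these manifolds over $n$. We ask how many cells it takes to decompose a Grassmannian compatibly with the coordinate hyperplanes. Throughout, ``cell'' means open cell, and the support of a vector is the set of positions of its nonzero coordinates.

\begin{defn}
A CW decomposition of $G(k,\Rn)$ or $G(k,\Rinfty)$ is \textbf{tame} if, whenever $V$ and $W$ lie in the same cell, the same supports occur among the vectors of $V$ as among the vectors of $W$.
\end{defn}

For triangulations this notion is due to Anderson and Davis \cite{AD}, who use it to pass from vector bundles to matroid bundles \cite{Z2}. Finite Grassmannians are known to have tame triangulations, and standard estimates bound their size.

\begin{theorem}\label{upper}
There is an absolute constant $c$ such that, for $2\le k\le n-2$, the Grassmannian $G(k,\Rn)$ has a tame triangulation with at most $2^{2^{ck(n-k)}}$ simplices.
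\end{theorem}

The main theorem of \cite{AD} says that $G(3,\Rinfty)$ has no tame triangulation. Its proof needs the closure of a cell to be a union of cells, and the authors point out that this can fail in a CW complex. Read in $G(3,\Rn)$, their configurations force a number of simplices in $G(3,\R^8)$ that is linear in $n$. We know of no later improvement. Our result applies to all CW decompositions, and shows that the double exponential in Theorem~\ref{upper} is necessary.

\begin{main}
Let $k\ge3$.
\begin{enumerate}
\item Suppose that $r=\lfloor (k-1)/2\rfloor\,(n-k-4)$ is at least $2$. Then every tame CW decomposition of $G(k,\Rn)$ has at least $2^{2^{r-2}}$ three-dimensional cells inside $G(k,\R^{k+2})$.
\item If $n\ge k+3$, every tame CW decomposition of $G(k,\Rn)$ has at least $2^{2^{k(n-k)/25}}$ cells.
\item There is no tame CW decomposition of $G(k,\Rinfty)$.
\end{enumerate}
\end{main}

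For example, when $n\ge9$, a tame CW decomposition of $G(3,\Rn)$ cuts the six-dimensional manifold $G(3,\R^5)$ into at least $2^{2^{n-9}}$ cells. By Theorem~\ref{upper}, part~2 is optimal up to the value of the constant, uniformly in $k$ and $n$.

Section~\ref{matroid} translates tameness into a condition on minors and proves Theorem~\ref{upper}. The Main Theorem is proved in Section~\ref{proof}. Section~\ref{generalize} extends the lower bound to other partitions and to complex Grassmannians. Section~\ref{context} applies the method to the problem of triangulating semialgebraic sets in singly exponential size, and answers it in the negative.

\section{Matroid strata and minors}\label{matroid}

The supports of the vectors in $V\in G(k,\Rn)$ determine, and are determined by, the set of nonzero Pl\"ucker coordinates of $V$. Either datum is the \emph{matroid} of $V$; see \cite{BLSWZ}. The subspaces with a given matroid form a \textbf{matroid stratum}. Thus a decomposition is tame exactly when each cell lies in one stratum. Permutations of the coordinates preserve tameness. So does $V\mapsto V^\perp$, which replaces each Pl\"ucker coordinate by the complementary one, up to sign.

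Put $m=n-k$, and identify a $k\times m$ matrix $A$ with the row space of $[\,I_k\mid A\,]$. This makes the space of matrices an open subset of $G(k,\Rn)$. Minors may have any size, so entries count as minors.

\begin{lemma}\label{minors}
In a tame CW decomposition, any set of matrices defined by prescribing the signs ($+$, $-$ or $0$) of some minors is a union of cells.
\end{lemma}

\begin{proof}
The space of matrices is the locus where one Pl\"ucker coordinate is nonzero, so it is a union of cells. Up to sign, the minors of $A$ are the other Pl\"ucker coordinates. On a cell, each minor therefore vanishes everywhere or nowhere. Since cells are connected, its sign is constant.
\end{proof}

The stratification was studied by Gelfand, Goresky, MacPherson and Serganova \cite{GGMS}, who saw that the closure of a stratum need not be a union of strata. Mn\"ev \cite{Mn} showed that the topology of a stratum can be arbitrarily complicated once $k\ge3$. In rank two, by contrast, Abawonse \cite{Ab} proved that the oriented matroid strata, on which the signs of the Pl\"ucker coordinates are fixed, form a regular CW decomposition. The same is elementary in rank one. So if $k\le2$ or $n-k\le 2$, there is a tame CW decomposition with at most $3^{n^2}$ cells, and the restrictions on $k$ and $n$ in part~2 are needed.

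For the upper bound we use two standard facts \cite[Chapters 5, 11 and 14]{BPR}. Suppose that $S,S_1,\dots,S_q\subset\R^N$ are defined by quantifier-free formulas in a common list of $s\ge2$ polynomials of degree at most $d$.
\begin{itemize}
\item Any coordinate projection of $S$ is defined by a quantifier-free formula in which the number and degrees of the polynomials are at most $(sd)^{2^{O(N)}}$.
\item If $S$ is compact and contains the $S_i$, then $S$ has a triangulation with at most $(sd)^{2^{O(N)}}$ simplices in which each $S_i$ is a union of open simplices.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $D=km$. Embed $G=G(k,\Rn)$ in $\R^{n^2}$ by orthogonal projection matrices. The secant directions of $G$ form a semialgebraic set of dimension at most $2D$, so a generic linear map $\pi:\R^{n^2}\to\R^{2D+1}$ embeds $G$.

For a $k$-subset $B$ of $\{1,\dots,n\}$, let $U_B\subset G$ be the set where the corresponding Pl\"ucker coordinate is nonzero. Let $M$ be the $k\times n$ matrix with the identity in the columns $B$ and a variable matrix $A$ in the others. Then $\pi(U_B)$ is the projection to the $y$-coordinates of
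$$\{(y,A)\in\R^{2D+1}\times\R^D:\ \det(MM^T)\,y=\pi(M^T\operatorname{adj}(MM^T)M)\}.$$
This set is given by $2D+1$ equations of degree at most $2k+1$, and there are at most $2^n\le 2^D$ choices of $B$. By the first fact, the sets $\pi(U_B)$ and their union $\pi(G)$ are defined by $2^{2^{O(D)}}$ polynomials of degree $2^{2^{O(D)}}$. By the second, $G$ has a triangulation with $2^{2^{O(D)}}$ simplices in which every $U_B$ is a union of open simplices. Such a triangulation is tame.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

As in \cite{AD}, we cut a fixed stratum along level sets of a cross-ratio, using closures of sets in larger strata. There are two new points. First, the cuts are recorded by the skeleta of the decomposition, which lets us treat CW complexes. Second, cuts already obtained can be intersected to give further cuts, and this squares their number at each step. The squaring is a geometric form of a device used by Davenport and Heintz \cite{DH} and Weispfenning \cite{We} to prove lower bounds for quantifier elimination.

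A \emph{manifold} will mean a nonempty subspace that is a topological manifold without boundary. We write $X^{(d)}$ for the $d$-skeleton of a CW complex $X$.

\begin{defn}
A $d$-manifold in $X$ is \textbf{skeletal} if it is contained in $X^{(d)}$.
\end{defn}

A $d$-manifold contains no cell of dimension greater than $d$. Hence a manifold that is a union of cells is skeletal.

\begin{lemma}\label{rules}
Let $Z$ and $W$ be skeletal $d$-manifolds in a CW complex $X$.
\begin{enumerate}
\item If $Z\cap W$ is a $(d-1)$-manifold, then it is skeletal.
\item If $Z\cap W=\emptyset$ and $\overline Z\cap W$ is a $(d-1)$-manifold, then $\overline Z\cap W$ is skeletal.
\item If $W$ is relatively closed in some union of cells, then $W$ contains a $d$-cell.
\end{enumerate}
\end{lemma}

\begin{proof}
A $d$-cell $e$ is open in $X^{(d)}$. So $W\cap e$ is open in $W$, and by invariance of domain it is open in $e$. It follows that $W^\circ=W\setminus X^{(d-1)}$ is open in $X^{(d)}$. The same holds for $Z^\circ=Z\setminus X^{(d-1)}$.

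If $Z^\circ\cap W^\circ$ were nonempty, it would contain a nonempty open subset of a $d$-cell. This cannot happen inside a $(d-1)$-manifold, which proves the first statement. For the second, note that $\overline Z\subset X^{(d)}$. The open subset $W^\circ$ of $X^{(d)}$ misses $Z$, so it misses $\overline Z$. Thus $\overline Z\cap W\subset X^{(d-1)}$.

For the third, choose a cell $e$ of largest dimension meeting $W$. Then $W\cap e$ is open in $W$, so it is a $d$-manifold and $\dim e=d$. The set $W\cap e$ is open in $e$ by the first paragraph, and closed in $e$ by hypothesis. Hence $e\subset W$.
\end{proof}

We describe the squaring step abstractly, since it will be used again in Section~\ref{context}. Let
$$C=\{(0,0)\}\cup(0,\infty)^2\subset\R^2,$$
let $F$ be a manifold, and let $r\ge2$. Write a point of $F\times C^r$ as $(f,v_1,\dots,v_r)$, with $v_a=(t_a,y_a)$. When $v_a\ne0$, its \textbf{slope} is $x_a=y_a/t_a$. Let $P_j$ be the set where $v_1,\dots,v_j$ are nonzero and $v_{j+1},\dots,v_r$ are zero. The coordinates $f,t_a,x_a$ identify $P_j$ with $F\times(0,\infty)^{2j}$.

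For distinct $a,b\le j$, a continuous map $g:(0,\infty)\to(0,\infty)$, and $\lambda>0$, put
$$H_j(a,b,g)=\{z\in P_j: x_b=g(x_a)\},\qquad K_j(\lambda)=\{z\in P_j:x_j=\lambda\}.$$
Each of these is a \emph{hypersurface} of $P_j$, by which we mean a relatively closed submanifold of codimension one.

\begin{lemma}\label{doubling}
Let $\mathcal G$ be a set of $s$ continuous injections $(0,\infty)\to(0,\infty)$ with pairwise disjoint images. Suppose that $F\times C^r$ is a subspace of a CW complex in which the following are skeletal:
\begin{itemize}
\item $P_1,\dots,P_r$ and $K_2(1)$;
\item $H_r(a,b,g)$, for all $a\ne b$ and all $g\in\mathcal G$.
\end{itemize}
Then $K_1(\lambda)$ is skeletal for at least $s^{2^{r-2}}$ values of $\lambda$.
\end{lemma}

\begin{proof}
Let $j<r$, let $H$ be a hypersurface of $P_j$, and let $\varphi:H\to(0,\infty)$ be continuous. Write $Z(H,\varphi)\subset P_{j+1}$ for the set obtained from the points $z\in H$ by replacing $v_{j+1}=0$ with $t\,(1,\varphi(z))$, for all $t>0$. We first prove:
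\begin{quote}
$(*)$ If $Z(H,\varphi)$ is the intersection of two skeletal hypersurfaces of $P_{j+1}$, then $H$ is skeletal.
\end{quote}
The set $Z=Z(H,\varphi)$ is homeomorphic to $H\times(0,\infty)$, so it is a manifold of dimension $\dim P_j=\dim P_{j+1}-2$. It is skeletal by part~1 of Lemma~\ref{rules}, and it is disjoint from $P_j$. Letting $t\to0$ shows that $H\subset\overline Z\cap P_j$. Equality holds because setting $v_{j+1}=0$ is continuous and $H$ is closed in $P_j$. Part~2 of Lemma~\ref{rules} now gives $(*)$.

We claim that for $2\le j\le r$, the set $H_j(a,b,g)$ is skeletal whenever $a,b\le j$ are distinct and $g$ is a composite of $2^{r-j}$ members of $\mathcal G$. For $j=r$ this is a hypothesis. For $j<r$, write $g=h'\circ h$, where $h$ and $h'$ are each composites of $2^{r-j-1}$ members. Then
\begin{equation}\label{compose}
H_{j+1}(a,j+1,h)\cap H_{j+1}(j+1,b,h')=Z\bigl(H_j(a,b,g),\,h(x_a)\bigr).
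\end{equation}
The claim follows from $(*)$ by downward induction on $j$.

Now let $g$ be a composite of $2^{r-2}$ members of $\mathcal G$. Since
$$H_2(2,1,g)\cap K_2(1)=Z\bigl(K_1(g(1)),\,1\bigr),$$
one more use of $(*)$ shows that $K_1(g(1))$ is skeletal. Finally, for a fixed $\ell$, the number $g_1\circ\dots\circ g_\ell(1)$ determines the sequence $(g_1,\dots,g_\ell)\in\mathcal G^\ell$. It determines $g_1$ because the images are disjoint, and then $g_2\circ\dots\circ g_\ell(1)$ because $g_1$ is injective.
\end{proof}

We next place $F\times C^r$ in the Grassmannian. Fix a tame CW decomposition of $G(k,\Rn)$. Put $p=\lfloor(k-1)/2\rfloor$, and assume that $r=p(m-4)\ge2$. Number the rows of $A$ from $0$ to $k-1$ and its columns from $1$ to $m$. If $k$ is even, we keep the last row equal to zero and ignore it. The rows in use are then $0,1,\dots,2p$.

Consider matrices whose first column $f$ lies in $F=(0,\infty)^{2p+1}$. Let $\hat A$ be obtained from $A$ by dividing row $i$ by $f_i$, for each $i$. The first column of $\hat A$ consists of ones, and we use $f$ and the other entries of $\hat A$ as coordinates. The minors of $\hat A$ have the same signs as those of $A$. By Lemma~\ref{minors}, a manifold defined by signs of minors of $\hat A$ is skeletal.

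A \textbf{slot} is a pair of positions in rows $2q-1$ and $2q$ of one of the columns $2,\dots,m-3$, where $1\le q\le p$. There are $r$ slots. Number them so that slot~$1$ occupies rows $1,2$ of column~$2$. Send $(f,v_1,\dots,v_r)$ to the matrix $A$ with first column $f$ for which $\hat A$ has $t_a,y_a$ in slot $a$, in that order, and zeros in all other positions of columns $2,\dots,m$. This embeds $F\times C^r$ in $G(k,\Rn)$. The last three columns are not used by the embedding, and we call them \textbf{spare}.

Each $P_j$ is defined by signs of entries. Within $P_2$, the set $K_2(1)$ is the zero set of the $2\times2$ minor formed by slot~$2$ and the first column of $\hat A$. So these sets are skeletal. We take $\mathcal G=\{L,R\}$, where
$$L(x)=\frac{x}{1+x},\qquad R(x)=1+x.$$
These are the maps that generate the Calkin--Wilf tree \cite{CW}. Their images are $(0,1)$ and $(1,\infty)$. The next lemma performs an addition by means of linear dependences, in the manner of von Staudt.

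\begin{lemma}\label{add}
For all $a\ne b$, the hypersurfaces $H_r(a,b,R)$ and $H_r(a,b,L)$ are skeletal.
\end{lemma}

\begin{proof}
To a point of $P_r$ associate three column vectors, with entries indexed by $0,\dots,2p$:
\begin{align*}
u_1&=(0,\ 1,x_a,\ 1,x_a,\ \dots,\ 1,x_a),\\
u_2&=(1,\ 1,x_b,\ 1,x_b,\ \dots,\ 1,x_b),\\
u_3&=(1,\ 0,1,\ 0,1,\ \dots,\ 0,1).
\end{align*}
For $0\le i\le3$, let $W_i$ be the set of matrices obtained from points of $P_r$ by filling the first $i$ spare columns of $\hat A$ with positive multiples of $u_1,\dots,u_i$ respectively. Thus $W_0=P_r$ and $W_i\cong P_r\times(0,\infty)^i$.

Each $W_i$ is defined by signs of minors of $\hat A$. Indeed, the zero and positive entries are specified by $1\times1$ minors. Two entries of a spare column are equal exactly when the $2\times2$ minor they form with the first column vanishes. Given these equalities, a spare column carries the ratio $x_a$ (or $x_b$) exactly when the $2\times2$ minor it forms with slot $a$ (or $b$) vanishes. Hence $W_i$ is skeletal.

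Let $Z_i$ be the part of $W_i$ lying over $H_r(a,b,R)$. It is a hypersurface of $W_i$. On $W_3$, the minor in rows $0,1,2$ and the three spare columns is a positive multiple of
$$\det\begin{pmatrix}0&1&1\\1&1&0\\x_a&x_b&1\end{pmatrix}=x_b-x_a-1.$$
So $Z_3$ is also defined by signs of minors, and is skeletal.

For $i=2,1,0$, the manifolds $Z_{i+1}$ and $W_i$ are disjoint, and both have dimension $\dim P_r+i$. Shrinking the $(i+1)$st spare column to zero shows that $Z_i\subset\overline{Z_{i+1}}\cap W_i$. Equality holds because $H_r(a,b,R)$ is closed in $P_r$. Three applications of part~2 of Lemma~\ref{rules} show that $Z_2$, $Z_1$ and $Z_0=H_r(a,b,R)$ are skeletal.

The equation $x_b=L(x_a)$ is equivalent to $1/x_b=1+1/x_a$. It is therefore handled by the same argument with rows $2q-1$ and $2q$ interchanged for every $q$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
\emph{Part 1.} By Lemmas~\ref{doubling} and~\ref{add}, $K_1(\lambda)$ is skeletal for at least $2^{2^{r-2}}$ values of $\lambda$. Fix one of them.

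For $\{1,2\}\subset J\subset\{0,\dots,2p\}$, let $Q_J$ be the set of matrices in which $A_{12}$, $A_{22}$ and the $A_{i1}$ with $i\in J$ are positive, and all other entries are zero. This is a union of cells and a manifold of dimension $|J|+2$. Let $T_J(\lambda)$ be the hypersurface of $Q_J$ given by
$$\frac{A_{11}A_{22}}{A_{12}A_{21}}=\lambda.$$
For $J=\{0,\dots,2p\}$ we have $Q_J=P_1$ and $T_J(\lambda)=K_1(\lambda)$. For any $J$ and any $i\notin J$, the manifolds $T_{J\cup\{i\}}(\lambda)$ and $Q_J$ are disjoint and of equal dimension, and
$$\overline{T_{J\cup\{i\}}(\lambda)}\cap Q_J=T_J(\lambda).$$
Removing indices one at a time and using part~2 of Lemma~\ref{rules}, we find that the $3$-manifold $T_{\{1,2\}}(\lambda)$ is skeletal. It is closed in $Q_{\{1,2\}}$, so it contains a $3$-cell by part~3 of that lemma.

These manifolds are disjoint for different $\lambda$. They lie in $G(k,\R^{k+2})$, since only the first two columns of $A$ are nonzero on them.

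\emph{Part 2.} Passing to orthogonal complements if necessary, assume that $3\le k\le m$. If $m\ge8$, then $r\ge4$, $p\ge k/4$ and $m-4\ge m/2$. Hence $r-2\ge r/2\ge km/16$, and part~1 applies. If $m\le7$, then $km\le49$ and $2^{2^{km/25}}<16$. In this case it suffices to note that each of the $\binom nk\ge20$ coordinate subspaces is a stratum by itself.

\emph{Part 3.} In a tame CW decomposition of $G(k,\Rinfty)$, each $G(k,\Rn)$ is a closed union of cells, hence a subcomplex, and its decomposition is tame. Letting $n\to\infty$ in part~1 gives infinitely many cells in $G(k,\R^{k+2})$. But a compact subset of a CW complex meets only finitely many cells.
\end{proof}

\section{Generalizations}\label{generalize}

Following \cite{AD}, call a partition \textbf{normal} if the closure of each part is a union of parts. Triangulations and stratifications satisfying the frontier condition are examples. For normal partitions the lower bound needs no assumption on the topology of the parts, and it holds over $\mathbb C$ as well.

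\begin{theorem}\label{normal}
Let $\K$ be $\R$ or $\mathbb C$, let $k\ge3$, and suppose that $r=\lfloor(k-1)/2\rfloor(n-k-4)\ge2$. Every finite normal partition of $G(k,\K^n)$ refining the matroid stratification has at least $2^{2^{r-2}}$ parts inside $G(k,\K^{k+2})$.
\end{theorem}

\begin{proof}
Repeat the proof of part~1 of the Main Theorem, replacing ``positive'' by ``nonzero'' and ``skeletal'' by ``a union of parts.'' Thus $C=\{0\}\cup(\K^*)^2$ and $F=(\K^*)^{2p+1}$, and composites of $L$ and $R$ are regarded as bijections of $\K\cup\{\infty\}$.

The sets to which we applied Lemma~\ref{minors} are now defined by the vanishing and nonvanishing of minors, so they are unions of parts. Unions of parts are preserved by intersection and, since the partition is finite and normal, by closure. This replaces parts~1 and~2 of Lemma~\ref{rules}, with no hypothesis on dimensions. Part~3 is replaced by the fact that a nonempty union of parts contains a part.

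Only equation \eqref{compose} changes. Its left side now lies over the subset of $H_j(a,b,g)$ where $h(x_a)\notin\{0,\infty\}$. This condition excludes at most two values of $x_a$, so the subset is dense in $H_j(a,b,g)$. The closure of the left side therefore still meets $P_j$ exactly in $H_j(a,b,g)$. The numbers $g(1)$ are the same positive rationals as before, and the rest of the proof is unchanged.
\end{proof}

The weak subdivisions of \cite{AD} are normal and locally finite, so Theorem~\ref{normal} is a quantitative form of the result there that the matroid stratification of $G(k,\Rinfty)$ has no weak subdivision. The bounds on the total number of cells or parts also hold for the generalized matroid stratification of $G(k,\Rn)$ defined by any finite spanning set of vectors. Such a set contains a basis, and after a linear change of coordinates its stratification refines the standard one.

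Some condition on boundaries is needed in these results. Choose a tame triangulation of each $G(k,\Rn)$, and keep only its open simplices outside $G(k,\R^{n-1})$. Together these partition $G(k,\Rinfty)$ into cells, each within one stratum, with finitely many in each finite Grassmannian. Our theorems show that for $k\ge3$ such a partition can be neither normal nor a CW decomposition.

\section{Tame triangulations and semialgebraic complexity}\label{context}

A semialgebraic subset of $\R^N$ defined by $s$ polynomials of degree at most $d$ has Betti numbers bounded singly exponentially in $N$. The known bound $(sd)^{2^{O(N)}}$ on the size of a triangulation is doubly exponential. Whether triangulations can be computed in singly exponential time is listed as an open problem in \cite{Ba}, and Basu and Karisani \cite[\S1.1]{BK} ask whether triangulations of singly exponential size exist at all. Kerber and Sagraloff \cite{KS} study the related question for hypersurfaces of growing degree in a fixed dimension.

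The Main Theorem concerns decompositions compatible with a family of subsets. For a single set, the singular locus can play the role of the matroid strata.

\begin{theorem}\label{semi}
For all $r,s\ge2$ there is an integer polynomial of degree at most $2sr^2$ in $2r+1$ variables, whose zero set $Y$ in the cube $[-1,1]^{2r+1}$ has the following property. Every CW decomposition of $Y$, and in particular every triangulation, has at least $s^{2^{r-2}}$ vertices.
\end{theorem}

\begin{proof}
Use the variables $w,t_1,y_1,\dots,t_r,y_r$. Take the product of the linear polynomials
$$w,\qquad t_a,\ y_a\quad(1\le a\le r),\qquad t_2-y_2,\qquad 2t_1+2y_1-1,$$
and the quadratic polynomials
$$q_{a,b,i}=y_b(t_a+y_a)-t_b\bigl(i(t_a+y_a)+y_a\bigr)\qquad(a\ne b,\ \ 0\le i<s).$$
Its degree is $2r+3+2sr(r-1)\le2sr^2$. Fix a CW decomposition of $Y$. Since $Y$ has empty interior in $\R^{2r+1}$, invariance of domain gives $Y=Y^{(2r)}$.

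Suppose that $\ell\ge1$ of the listed factors vanish at a point $z$ of the open cube and have linearly independent gradients there. We claim that $z\in Y^{(2r+1-\ell)}$. In a small ball about $z$, the common zeros of any $j\ge1$ of these factors form a manifold of dimension $2r+1-j$. For $j=1$ this manifold is skeletal because $Y=Y^{(2r)}$. For $j>1$ it is the intersection of two of the manifolds for $j-1$, so it is skeletal by induction and part~1 of Lemma~\ref{rules}. This proves the claim.

Let $F$ be a point. Embed $C^r$ in $Y\cap\{w=0\}$ by applying $(t,y)\mapsto(t,y)/(1+t+y)$ to each factor. The embedding preserves slopes, and its image lies in the open cube. Let $\mathcal G$ consist of the maps
$$g_i(x)=i+\frac{x}{1+x}\qquad(0\le i<s),$$
which are injective and have the disjoint images $(i,i+1)$.

The hypotheses of Lemma~\ref{doubling} follow from the claim. For $P_j$, use the factors $w$ and $t_a,y_a$ with $a>j$. For $K_2(1)$, add $t_2-y_2$ to the factors used for $P_2$. For $H_r(a,b,g_i)$, use $w$ and $q_{a,b,i}$, noting that $\partial q_{a,b,i}/\partial y_b=t_a+y_a>0$ on $P_r$. So the open segment $K_1(\lambda)$ is skeletal for at least $s^{2^{r-2}}$ values of $\lambda$.

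The open segment $P_1\cap\{2t_1+2y_1=1\}$ is also skeletal, by the claim. It meets each $K_1(\lambda)$ in a single point, and these points are distinct. By part~1 of Lemma~\ref{rules}, the points that lie on skeletal segments $K_1(\lambda)$ are vertices.
\end{proof}

Taking $s=2$ and $N=2r+1$ gives a compact semialgebraic set in $\R^N$, defined by one equation of degree less than $N^2$ and $2N$ linear inequalities, for which every triangulation has at least $2^{2^{(N-5)/2}}$ vertices. Triangulations of singly exponential size therefore do not exist in general. Fixing $N$ and letting $s$ grow shows that the exponent of the degree $d$ in the bound $(sd)^{2^{O(N)}}$ must itself be exponential in $N$.

The argument depends on the homeomorphism type of $Y$. It leaves open whether semialgebraic sets are homotopy equivalent to complexes of singly exponential size, the weaker question studied in \cite{BK}.

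\end{document}
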